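\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\def\R{\mathbb R}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\M{\mathbb M}
\def\cF{\mathcal F}
\def\cR{\mathcal R}
\def\dif{\mathrm d}
\def\e{\mathrm e}
\def\eps{\varepsilon}

\begin{document}

\title[Strong solutions of SDEs with Morrey and Kato class drifts]{The integrability threshold for strong solutions of SDEs with Morrey and Kato class drifts}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Brownian motion with a Kato class drift is unique in law. We show that it need not be a strong solution. In every dimension $d\geq2$ we construct a time independent, divergence free drift, lying in all subcritical Morrey spaces with integrability exponent $p<2$, for which no starting point admits a strong solution. By means of a truncated two-point inequality we also prove pathwise uniqueness in the subcritical Morrey spaces of weak type $2$. Thus $p=2$ is the exact threshold.
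\end{abstract}

\maketitle

\section{Introduction and Main Results}

Let $d\geq2$ and let $b:\R^d\to\R^d$ be a Borel function. We study the stochastic differential equation (SDE)
\begin{equation}\label{sde}
\dif X_t=b(X_t)\dif t+\dif W_t,\qquad X_0=x,
\end{equation}
where $W$ is a $d$-dimensional Brownian motion on a filtered probability space satisfying the usual conditions. A (weak) solution is a continuous adapted process such that $\int_0^t|b(X_s)|\dif s<\infty$ for all $t$ and \eqref{sde} holds. It is strong if it is adapted to the augmented filtration of $W$. The theories of weak and of strong solutions have both been carried far beyond bounded drifts, but they stop at different places.

\medskip

On the side of weak solutions, Bass and Chen \cite{BC} proved existence and uniqueness in law when $b$ belongs to the Kato class, that is,
\begin{equation}\label{kato}
\lim_{r\to0}\sup_{x\in\R^d}\int_{|y-x|<r}\frac{|b(y)|}{|x-y|^{d-1}}\,\dif y=0.
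\end{equation}
They even allow $b$ to be a measure. Two-sided Gaussian estimates for this process were obtained by Kim and Song \cite{KS}. Kinzebulatov \cite{Ki} treated Morrey drifts of critical order with any integrability exponent $p>1$. None of these results requires $b$ to be locally square integrable.

\medskip

On the side of strong solutions, the theorems of Zvonkin \cite{Zv} and Veretennikov \cite{Ve} for bounded drifts were extended to $b\in L^q$, $q>d$, by Krylov and R\"ockner \cite{KR}, and to critical Lebesgue spaces in \cite{Kr1,RZ}. Krylov \cite{Kr2} went on to Morrey drifts with exponent $p>2$, and Kinzebulatov and Madou \cite{KM} to form-bounded drifts. Sobolev differentiability in the starting point was studied in \cite{FF,MNP,XZ}. All these results assume at least $b\in L^2_{loc}$. In dimension one, local integrability of $b$ already gives pathwise uniqueness (cf.\ \cite{LG}). For $d\geq2$ it has remained open, as far as we know, whether the process of Bass and Chen is a strong solution, and whether the exponent $2$ is needed.

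The closest negative results are the following. Bass and Burdzy \cite[Theorem 4.1]{BB} found a reflected SDE in a three-dimensional half-space, with an elliptic diffusion coefficient that is H\"older continuous of order $\gamma<1/2$, for which pathwise uniqueness fails. Recently, Hess-Childs and Rowan \cite{HR} constructed, for each $\rho\in(0,1/2)$, a drift in $L^\infty_tC^{-\rho}_x\cap L^1_tC^0_x$ for which uniqueness holds in law but not pathwise. Their drift depends on time, and their theorem makes no assertion about Kato or Morrey classes.

\medskip

In this paper we answer both questions. Write $B_r(x)$ for the open ball, $B_r:=B_r(0)$, and for $p\geq1$, $\beta>0$ put
\begin{align*}
\|f\|_{p,\beta}&:=\sup_{x\in\R^d,\,r\leq1}r^\beta\Big(\frac1{|B_r|}\int_{B_r(x)}|f|^p\Big)^{1/p},\\
\|f\|^*_{2,\beta}&:=\sup_{x\in\R^d,\,r\leq1,\,s>0}r^\beta s\Big(\frac{|\{|f|>s\}\cap B_r(x)|}{|B_r|}\Big)^{1/2}.
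\end{align*}
The corresponding Morrey spaces are denoted by $\M^p_\beta$ and $\M^{2,*}_\beta$. For $1\leq p<2$,
$$
\M^2_\beta\subset\M^{2,*}_\beta\subset\M^p_\beta\subset\M^1_\beta .
$$
The subcritical range is $\beta<1$. In this range every $b\in\M^1_\beta$ satisfies \eqref{kato}. Our first result is

\begin{theorem}\label{main1}
Let $\beta\in(0,1)$.
\begin{enumerate}[\bf (A)]
\item If $b\in\M^{2,*}_\beta$, then for every $x\in\R^d$ pathwise uniqueness holds for SDE \eqref{sde}, and there is a strong solution $X_t(x)$.
\item If $b\in\M^2_\beta$, then $X_t(x)$ has a jointly continuous version which is weakly differentiable in $x$, and for all $T>0$, $p\geq2$,
$$
\operatorname*{ess\,sup}_{x\in\R^d}\ \E\Big(\operatorname*{ess\,sup}_{t\leq T}|\nabla X_t(x)|^p\Big)<\infty .
$$
\end{enumerate}
\end{theorem}

Part {\bf(B)} is close to known results (cf.\ \cite{KM,XZ}) and is included for comparison. Part {\bf(A)} reaches drifts that are not locally square integrable.

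\begin{example}
Suppose that $b$ is measurable and $|b(x)|\leq C(1+|x_1|^{-1/2})$. The set $\{|x_1|^{-1/2}>s\}$ fills at most a fraction $Cs^{-2}r^{-1}$ of any ball of radius $r$. Hence $b\in\M^{2,*}_{1/2}$ and {\bf(A)} applies. No sign or regularity condition is needed.
\end{example}

Our second and main result shows that the exponent $2$ cannot be lowered, however small $\beta$ is.

\begin{theorem}\label{main2}
For every $d\geq2$ there is a divergence free vector field $b$ on $\R^d$, smooth outside the hyperplane $\{x_1=0\}$, such that
\begin{equation}\label{allp}
b\in\M^p_\beta\quad\text{for all }p\in[1,2)\text{ and all }\beta\in(0,1),
\end{equation}
and the following statements hold for every starting point $x\in\R^d$.
\begin{enumerate}[\bf (A)]
\item SDE \eqref{sde} has a weak solution. It is unique in law, and its transition density satisfies two-sided Gaussian bounds on bounded time intervals.
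\item SDE \eqref{sde} has no strong solution, and pathwise uniqueness fails.
\end{enumerate}
\end{theorem}

In particular, Brownian motion with a Kato class drift is in general not a strong solution, even if the drift is a function. The two theorems together give

\begin{corollary}\label{cor1}
Let $d\geq2$, $p\geq1$ and $\beta\in(0,1)$. Pathwise uniqueness holds for SDE \eqref{sde} for every $b\in\M^p_\beta$ if and only if $p\geq2$.
\end{corollary}

Zvonkin's transformation carries the example over to multiplicative noise.

\begin{corollary}\label{cor2}
For every $d\geq2$ there are a bounded Lipschitz vector field $\tilde b$ and a bounded, uniformly elliptic matrix field $\sigma$, which belongs to $C^\alpha(\R^d)\cap W^{1,p}_{loc}(\R^d)$ for all $\alpha<1$ and $p<2$, such that pathwise uniqueness fails for $\dif U_t=\tilde b(U_t)\dif t+\sigma(U_t)\dif W_t$ from every starting point.
\end{corollary}

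\begin{remark}
By \eqref{heat} below, the drift in Theorem \ref{main2} lies in the Besov space $C^{-\rho}$ for every $\rho>0$. So the failure of pathwise uniqueness in $C^{-\rho}$ discovered in \cite{HR} also occurs for one time independent field in the plane, for all $\rho$ at once.
\end{remark}

Our starting point is the method of Xie and Zhang \cite{XZ}. They avoid the derivative flow and work with two-point inequalities of Haj\l asz type \cite{Ha},
$$
|f(x)-f(y)|\leq|x-y|\big(g(x)+g(y)\big).
$$
Such an inequality for the coefficients, combined with Krylov and Khasminskii estimates for $\int g^2(X_s)\dif s$, yields one for the moments of $X_t(x)-X_t(y)$. The square comes from the quadratic variation of the difference of two solutions. For Theorem \ref{main1} we allow an additive error $\eps$ in the inequality and find that the cost in $g^2$ is only $\log(1/\eps)$. This is just enough for the logarithmic functional of Crippa and De Lellis \cite{CD}; see \cite{CJ} and \cite[Theorem 3.7]{BB} for earlier uses of that functional in SDEs.

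For Theorem \ref{main2} we make the same quadratic variation large. The drift consists of sparse, needle-shaped eddies on infinitely many scales. Two solutions which are neither too close nor too far apart never meet eddies of a given scale at the same time. They therefore receive orthogonal kicks, and the resulting separation activates the next coarser scale. The idea of a cascade in which each scale amplifies the separation through Gaussian fluctuations is that of \cite{HR}. Here the scales cannot be switched on and off in time, so the finer ones keep acting, and the difference of the two solutions is close to a planar martingale that could return to the origin. We prevent this by alternating the direction of the needles, and quantify the effect by Knight's theorem and a hitting estimate (Lemma \ref{Lhit}).

\medskip

The paper is arranged as follows. Section 2 contains the Krylov estimates, Zvonkin's transformation and the two-point inequality in Morrey spaces. Theorem \ref{main1} is proved in Section 3. The construction and the proofs of Theorem \ref{main2} and Corollary \ref{cor2} occupy Section 4.

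The letters $C,c$ stand for positive constants that may vary from one occurrence to the next. In estimates for solutions they depend on $b$ only through its Morrey norms.

\section{Preliminaries}

Let $P_t$ be the heat semigroup generated by $\frac12\Delta$, and $\cR_\lambda:=\int_0^\infty\e^{-\lambda t}P_t\,\dif t$ for $\lambda\geq1$. Covering $\R^d$ by cubes of side $\sqrt{t\wedge1}$, one finds
\begin{equation}\label{heat}
\|\nabla^jP_tf\|_\infty\leq Ct^{-j/2}(t\wedge1)^{-\mu/2}\|f\|_{1,\mu},\qquad j=0,1,2,\quad \mu\in(0,2).
\end{equation}
Integration in $t$ gives, for $\mu\in(0,1)$,
\begin{equation}\label{res}
\|\cR_\lambda f\|_{C^1_b}\leq C\lambda^{(\mu-1)/2}\|f\|_{1,\mu},\qquad [\nabla\cR_\lambda f]_{C^{1-\mu}}\leq C\|f\|_{1,\mu}.
\end{equation}
Convolution with a mollifier $\varrho_n$ does not increase $\|\cdot\|_{1,\mu}$. By treating small and large balls separately, we also see that for $\mu>\beta$ and $R>0$,
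\begin{equation}\label{interp}
\sup_n\|f_n\|_{1,\beta}<\infty\ \text{ and }\ f_n\to0\text{ in }L^1_{loc}\quad\Longrightarrow\quad\|f_n1_{B_R}\|_{1,\mu}\to0 .
\end{equation}

In the next three lemmas, $\beta\in(0,1)$ and $b\in\M^1_\beta$. They are versions of standard facts (cf.\ \cite{BC,KS,XZ}). We include proofs because we need them for arbitrary solutions and with uniform constants.

\begin{lemma}\label{Lkry}
Let $X$ be any solution of \eqref{sde}. For $\mu\in[\beta,1)$, $T>0$ and every Borel function $f$,
\begin{equation}\label{kry}
\E\int_0^T|f(X_s)|\dif s\leq C\|f\|_{1,\mu}.
\end{equation}
Moreover, if $f\in\M^1_\beta$ and $u=\cR_\lambda f$, then
\begin{equation}\label{ito}
\dif u(X_t)=(\lambda u-f+b\cdot\nabla u)(X_t)\dif t+\nabla u(X_t)\cdot\dif W_t .
\end{equation}
\end{lemma}

\begin{proof}
Let $\tau_n:=T\wedge\inf\{t:\int_0^t|b(X_s)|\dif s\geq n\}$ and $\nu(f):=\E\int_0^{\tau_n}\e^{-\lambda s}f(X_s)\dif s$, so that $\nu(|b|)\leq n$. For $f\in C_c^\infty$, It\^o's formula for $\e^{-\lambda t}\cR_\lambda f(X_t)$ and \eqref{res} give
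$$
|\nu(f)|\leq C\lambda^{(\mu-1)/2}\|f\|_{1,\mu}\big(1+\nu(|b|)\big).
$$
Since $\|f\|_{1,\mu}\leq C\|f\|_{L^{d/\mu}}$, the measure $\nu$ is absolutely continuous. By mollification the inequality extends to bounded Borel $f$ with compact support, and by monotone convergence to all Borel $f\geq0$. Taking $\mu=\beta$, $f=|b|$ and $\lambda$ large, we obtain $\nu(|b|)\leq1$. Letting $n\to\infty$ proves \eqref{kry}.

For \eqref{ito}, apply It\^o's formula to $u*\varrho_n=\cR_\lambda(f*\varrho_n)$ up to the exit time from $B_R$. By \eqref{res}, $u*\varrho_n\to u$ in $C^1_b$. The term containing $f*\varrho_n$ converges by \eqref{interp} and \eqref{kry}.
\end{proof}

By \eqref{res}, if $\lambda$ is large enough then $u\mapsto\cR_\lambda(b+(\nabla u)b)$ is a contraction of the ball $\{\|u\|_{C^1_b}\leq1/2\}$ in $C^1_b(\R^d;\R^d)$. We fix such a $\lambda$ and denote the fixed point by $u$. Thus
\begin{equation}\label{u}
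u=\cR_\lambda f,\qquad f:=b+(\nabla u)b,\qquad |f|\leq2|b|,\qquad\|\nabla u\|_\infty\leq\tfrac12 ,
\end{equation}
and $\Phi(x):=x+u(x)$ is a bi-Lipschitz $C^1$-diffeomorphism of $\R^d$.

\begin{lemma}\label{Lzv}
Every solution $X$ of \eqref{sde} satisfies
\begin{equation}\label{zv}
\dif\Phi(X_t)=\lambda u(X_t)\dif t+\nabla\Phi(X_t)\dif W_t .
\end{equation}
The law of $(X,W)$ is determined by $x$. The process $X$ is strong Markov with respect to the given filtration, and its transition density satisfies
\begin{equation}\label{gauss}
C^{-1}t^{-d/2}\e^{-C|x-y|^2/t}\leq p_t(x,y)\leq Ct^{-d/2}\e^{-c|x-y|^2/t},\qquad t\leq T .
\end{equation}
For $p\geq2$, $\mu\in(0,2)$, $h\in(0,1]$, Borel $g$ and any bounded stopping time $\tau$,
\begin{gather}
\E\sup_{s\leq h}|X_{\tau+s}-X_\tau|^p\leq Ch^{p/2},\label{mom}\\
\E\Big(\int_\tau^{\tau+h}|g(X_s)|\dif s\,\Big|\,\cF_\tau\Big)\leq Ch^{1-\mu/2}\|g\|_{1,\mu}.\label{kry2}
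\end{gather}
\end{lemma}

\begin{proof}
Formula \eqref{zv} follows from \eqref{ito} and \eqref{u}, and it implies \eqref{mom}. The process $\Phi(X)$ solves an SDE with bounded Lipschitz drift and with bounded, uniformly elliptic, H\"older continuous diffusion coefficient $\nabla\Phi\circ\Phi^{-1}$. Such an equation has a well-posed martingale problem \cite{SV}, and its density obeys two-sided Gaussian bounds whose constants depend only on $T$, the ellipticity and the H\"older norms (see, e.g., \cite{MPZ}). These properties pass to $X$ through $\Phi^{-1}$, and $W$ is a function of $X$ by \eqref{sde}. Finally, \eqref{kry2} follows from the strong Markov property, \eqref{gauss} and \eqref{heat}.
\end{proof}

\begin{lemma}\label{Lapp}
Let $b^n$ be bounded Lipschitz fields with $\sup_n\|b^n\|_{1,\beta}<\infty$ and $b^n\to b$ in $L^1_{loc}$. Let $X^n$ solve \eqref{sde} with drift $b^n$. Then $(X^n,W)$ converges in law to a solution of \eqref{sde}. In particular, taking $b^n=b*\varrho_n$, a weak solution exists.
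\end{lemma}

\begin{proof}
The sequence is tight by \eqref{mom}. Let $(X,W)$ be a limit point. Then $W$ is a Brownian motion in the filtration of $(X,W)$. Estimate \eqref{kry} passes to $X$ for $f\in C_c$, and extends to Borel $f$ as before. Fix $\mu\in(\beta,1)$. For all $l,n,R$,
$$
\E\Big(1_{\{\sup_{t\leq T}|X^n_t|<R\}}\sup_{t\leq T}\Big|X^n_t-x-W_t-\int_0^tb^l(X^n_s)\dif s\Big|\Big)\leq C\|(b^n-b^l)1_{B_R}\|_{1,\mu}.
$$
Let $n\to\infty$, then $l\to\infty$, and then $R\to\infty$. By \eqref{interp} and \eqref{kry}, the pair $(X,W)$ solves \eqref{sde}. Its law is unique by Lemma \ref{Lzv}.
\end{proof}

We next prove the two-point inequality. The splitting in the proof is the usual one for Morrey spaces (cf.\ \cite{CF}).

\begin{lemma}\label{Ltwo}
Let $\beta\in(0,1)$ and $f\in\M^2_\beta$. There is a Borel function $g:\R^d\to[0,\infty]$ with $\|g\|_{2,\beta}\leq C\|f\|_{2,\beta}$ such that for all $x\neq y$,
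$$
|\nabla\cR_\lambda f(x)-\nabla\cR_\lambda f(y)|\leq|x-y|\big(g(x)+g(y)\big).
$$
\end{lemma}

\begin{proof}
Given a ball $B=B_r(x)$ with $r\leq1$, write $f=f1_{2B}+f1_{(2B)^c}$. The operator $\nabla^2\cR_\lambda$ is bounded on $L^2$, and away from the origin its kernel is bounded by $C|z|^{-d}\e^{-c|z|}$. So the first part contributes at most $Cr^{-\beta}\|f\|_{2,\beta}$ to the quadratic mean of $\nabla^2\cR_\lambda f$ over $B$. Summing over dyadic annuli, the second part is bounded on $B$ by the same quantity. Hence $\|\nabla^2\cR_\lambda f\|_{2,\beta}\leq C\|f\|_{2,\beta}$.

Let $\mathcal M$ be the maximal operator over radii at most $2$. The same splitting and the $L^2$ maximal theorem show that $\mathcal M$ is bounded on $\M^2_\beta$. For a continuous $v\in W^{1,1}_{loc}$ and $0<|x-y|\leq1$ one has
$$
|v(x)-v(y)|\leq C|x-y|\big(\mathcal M|\nabla v|(x)+\mathcal M|\nabla v|(y)\big);
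$$
see \cite{Ha} and \cite[Lemma 2.2]{XZ}. It remains to take $g:=C\mathcal M|\nabla^2\cR_\lambda f|+\|\nabla\cR_\lambda f\|_\infty$ and to use \eqref{res}.
\end{proof}

\section{Proof of Theorem \ref{main1}}

Let $u$ and $f$ be as in \eqref{u}. For a drift of weak type the two-point inequality survives in the following truncated form.

\begin{lemma}\label{Ltrunc}
Let $b\in\M^{2,*}_\beta$ with $\beta\in(0,1)$. For each $\eps\in(0,1/2)$ there is a Borel function $g_\eps\geq0$ with $\|g_\eps\|^2_{2,\beta}\leq C\log(1/\eps)$ such that for all $x\neq y$,
\begin{equation}\label{trunc}
|\nabla u(x)-\nabla u(y)|\leq|x-y|\big(g_\eps(x)+g_\eps(y)\big)+C\eps .
\end{equation}
\end{lemma}

\begin{proof}
Choose $\kappa\in(0,1)$ with $\mu:=\beta(1+\kappa)<1$, and put $N:=\eps^{-1/\kappa}$. Split $f=f_1+f_2$, where $f_1:=f1_{\{|b|\leq N\}}$. For $r\leq1$,
$$
\frac1{|B_r|}\int_{B_r(x)}|b|^21_{\{|b|\leq N\}}\leq1+C\int_1^Ns\cdot s^{-2}r^{-2\beta}\dif s\leq Cr^{-2\beta}\log N .
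$$
Thus $\|f_1\|^2_{2,\beta}\leq C\log(1/\eps)$, and we apply Lemma \ref{Ltwo} to $f_1$. Since $|f_2|\leq2N^{-\kappa}|b|^{1+\kappa}$ and $b\in\M^{1+\kappa}_\beta$, we have $\|f_2\|_{1,\mu}\leq C\eps$. By \eqref{res}, $\|\nabla\cR_\lambda f_2\|_\infty\leq C\eps$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
Let $X,Y$ be solutions on the same filtered space with the same $W$, and set $D_t:=\Phi(X_t)-\Phi(Y_t)$. Then $|X_t-Y_t|\leq2|D_t|$. By \eqref{zv}, \eqref{trunc} and It\^o's formula, for $s\leq t$,
\begin{equation}\label{log}
\log\frac{\eps^2+|D_t|^2}{\eps^2+|D_s|^2}\leq M_t-M_s+C(A_t-A_s),
\end{equation}
where
$$
A_t:=\int_0^t\big(1+g_\eps^2(X_r)+g_\eps^2(Y_r)\big)\dif r
$$
and $M$ is a continuous martingale with $M_0=0$ and $\langle M\rangle_t\leq CA_t$.

\medskip\noindent
{\bf(A)} Suppose that $X_0=Y_0$. Fix $T>0$ and put $\tau:=T\wedge\inf\{t:X_t\neq Y_t\}$, so that $D_\tau=0$. For $h\in(0,1]$ and $\eta>0$ let
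$$
\tau':=(\tau+h)\wedge\inf\{t\geq\tau:|D_t|\geq\eta\}.
$$
We take expectations in \eqref{log} between $\tau$ and $\tau'$, and use \eqref{kry2} with $\mu=2\beta$. This gives
$$
\P\Big(\sup_{t\in[\tau,\tau+h]}|D_t|\geq\eta\Big)\log\Big(1+\frac{\eta^2}{\eps^2}\Big)\leq Ch^{1-\beta}\log\frac1\eps .
$$
Divide by $\log(1/\eps)$, let $\eps\to0$, and then let $\eta\to0$. We find that $D$ vanishes identically on $[\tau,\tau+h]$ outside an event of probability $Ch^{1-\beta}$. On $\{\tau<T\}$ it does not vanish identically on this interval, whatever $h$ is. Hence $\P(\tau<T)=0$, which is pathwise uniqueness. Strong existence follows from Lemma \ref{Lapp} and the Yamada--Watanabe theorem.

\medskip\noindent
{\bf(B)} If $b\in\M^2_\beta$, then Lemma \ref{Ltwo} applies to $f$ itself, and we may use one function $g\in\M^2_\beta$ for all $\eps$. By \eqref{kry2} and Khasminskii's lemma, $\E\e^{\kappa A_T}\leq C_{\kappa,T}$ for every $\kappa>0$, uniformly in the starting points. Exponentiating \eqref{log}, using the H\"older and Doob inequalities and letting $\eps\to0$, we get
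$$
\E\sup_{t\leq T}|X_t(x)-X_t(y)|^p\leq C|x-y|^p,\qquad p\geq2 .
$$
Kolmogorov's criterion provides a continuous version. Now \cite[Theorem 1.1]{XZ} states the following: a random field on a ball which is bounded and $L$-Lipschitz as a map into $L^p(\Omega;L^\infty([0,T]))$ is weakly differentiable, and at almost every point its partial derivatives have norm at most $L$ in that space. This finishes the proof.
\end{proof}

\section{Proof of Theorem \ref{main2}}

We work in the plane until the last step. We begin with two lemmas. The first is an averaging estimate.

\begin{lemma}\label{Lcell}
Let $X$ solve \eqref{sde} with $\|b\|_{1,1/2}\leq1$. Let $F$ be a bounded Borel function whose integral vanishes on every cell of a square grid of side $\ell\leq1/2$. Then
$$
\E\sup_{t\leq1}\Big|\int_0^tF(X_s)\dif s\Big|\leq C\ell\log(1/\ell)\|F\|_\infty .
$$
\end{lemma}

\begin{proof}
For $t\geq\ell^2$ we may subtract from the kernel of $\nabla^jP_t$ its value at the centre of each cell. This gives
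$$
\|\nabla^jP_tF\|_\infty\leq Ct^{-j/2}\min(1,\ell t^{-1/2})\|F\|_\infty,\qquad j=0,1 .
$$
Hence $\|\cR_1F\|_{C^1_b}\leq C\ell\log(1/\ell)\|F\|_\infty$. The claim follows from \eqref{ito}, Doob's inequality and \eqref{kry} with $f=|b|$.
\end{proof}

The second lemma says that two independent Brownian motions, run with different clocks, are rarely small together. What matters is that the bound contains the geometric mean of $L_1$ and $L_2$.

\begin{lemma}\label{Lhit}
Let $B^1,B^2$ be independent linear Brownian motions. Let $\Sigma_1,\Sigma_2:[a,a']\to(0,\infty)$ be deterministic, continuous and nondecreasing, with $\log(\Sigma_m(a')/\Sigma_m(a))\leq L_m$ and $L_m\geq1$. Then for $\eta\in(0,1)$,
$$
\P\Big(\exists t\in[a,a']:\ |B^m(\Sigma_m(t))|\leq\eta\sqrt{\Sigma_m(t)}\ \text{ for }m=1,2\Big)\leq\frac{C\sqrt{L_1L_2}}{\log(1/\eta)}.
$$
\end{lemma}

\begin{proof}
Parametrize the curve $(\log\Sigma_1,\log\Sigma_2)$ by $s=\sum_mL_m^{-1}\log(\Sigma_m(t)/\Sigma_m(a))$, which ranges over a subinterval of $[0,2]$, and continue the curve as a constant up to $s=3$. Its components $y_m(s)$ are nondecreasing and $L_m$-Lipschitz. Put
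$$
\xi_m(s):=\e^{-y_m(s)/2}B^m(\e^{y_m(s)}),\qquad I:=\int_0^31\big\{|\xi_m(s)|\leq2\eta\sqrt{L_m},\ m=1,2\big\}\dif s .
$$
For each $s$, the variables $\xi_1(s),\xi_2(s)$ are independent and standard normal. So $\E I\leq C\eta^2\sqrt{L_1L_2}$.

Let $\tau$ be the first $s$ at which $|\xi_1|,|\xi_2|\leq\eta$. On $\{\tau\leq2\}$, and given the past up to $\tau$, the variables $\xi_m(\tau+s)$ are independent and Gaussian, with means in $[-\eta,\eta]$ and variances at most $L_ms$. For $s\in[\eta^2,1]$, each of them therefore lies in $[-2\eta\sqrt{L_m},2\eta\sqrt{L_m}]$ with conditional probability at least $c\eta/\sqrt s$. Consequently $\E I\geq c\,\P(\tau\leq2)\,\eta^2\log(1/\eta)$, and the lemma follows.
\end{proof}

\subsection*{Construction of the drift}
For large integers $k$ put
\begin{gather*}
\delta_k:=\e^{-k^5},\qquad r_k:=\delta_k^{\,k},\qquad w_k:=r_k\delta_k^{15},\qquad\rho_k:=r_k\delta_k^{35},\qquad\ell_k:=r_k\delta_k^{-\sqrt k},\\
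\theta_k:=\frac{w_k\rho_k}{\ell_k^2}=\delta_k^{2\sqrt k+50},\qquad a_k:=r_k\theta_k^{-1/2},\qquad R_k:=\e^{-k^2},\qquad t_k:=\e^{2k}R_k^2 .
\end{gather*}
The eddies of level $k$ will have length of order $w_k$, width of order $\rho_k$, spacing $\ell_k$ and density of order $\theta_k$. They will sit at distance of order $R_k$ from the line $\{x_1=0\}$, and produce displacements of order at most $r_k$. As $k\to\infty$, for each fixed $n$,
\begin{equation}\label{scales}
r_{k+n}=r_k\delta_k^{6n+o(1)},\qquad\delta_{k+n}=\delta_k^{1+o(1)},\qquad w_k,\ \rho_k,\ \ell_k,\ a_k=r_k^{1+o(1)} .
\end{equation}
Only levels $k\geq k_0$ are used, where $k_0$ is a large absolute constant. It is chosen so that all inequalities below that hold for large $k$ hold for $k\geq k_0$. The constants $C$ do not depend on $k_0$.

Let $i(k):=1$ for odd $k$ and $i(k):=2$ for even $k$, and let $i'(k)$ be the other index. Fix a nonzero $\psi\in C_c^\infty((-\frac18,\frac18))$ and define
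$$
V_k:=c_k\nabla^\perp\big[\psi(x_{i(k)}/w_k)\,\psi(x_{i'(k)}/\rho_k)\big],
$$
where $c_k>0$ is determined by
\begin{equation}\label{norm}
\int_{\R^2}|\nabla V_k^{i(k)}|^2\dif x=\tfrac12r_k^2\ell_k^2 .
\end{equation}
The left side is comparable to $c_k^2\rho_k^{-4}w_k\rho_k$, so that $c_k\leq Ca_k\rho_k^2$.

Consider the square grid of side $\ell_k$. Let $S_k=I_k\times\R$ be the union of its cells contained in $\{R_k\leq x_1\leq2R_k\}$. Put
$$
v_k:=\sum_zV_k(\cdot-z),\qquad b_k:=-\tfrac12\Delta v_k,\qquad H_k:=\nabla v_k^{i(k)},
$$
where $z$ runs over the centres of the cells in $S_k$. These fields vanish outside the set $E_k\subset S_k$ formed by the rectangles of size $\frac14w_k\times\frac14\rho_k$ around these centres. Moreover, $\operatorname{div}b_k=0$ and
\begin{equation}\label{size}
|v_k|\leq Ca_k\rho_k,\qquad|\nabla v_k|\leq Ca_k,\qquad|\nabla v_k^{i'(k)}|\leq Ca_k\delta_k^{20},\qquad|b_k|\leq Ca_k/\rho_k .
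\end{equation}
Two points of the same rectangle are closer than $w_k$, and two points of different rectangles are farther apart than $\ell_k/2$. Thus
\begin{equation}\label{miss}
w_k\leq|x-y|\leq\ell_k/2\quad\Longrightarrow\quad x\notin E_k\ \text{ or }\ y\notin E_k .
\end{equation}
The strips $S_k$ are disjoint, and we define
$$
b:=\sum_{k\geq k_0}b_k,\qquad b^J:=\sum_{k=k_0}^Jb_k .
$$

The set $E_k$ fills at most a fraction $C\theta_k$ of any disc of radius at least $\ell_k$. Treating radii above and below $\ell_k$ separately, we get from \eqref{size}
$$
\|b_k\|_{p,\beta}\leq C\frac{a_k}{\rho_k}\big(\theta_k^{1/p}+\ell_k^\beta\big)=C\Big(\delta_k^{-35}\theta_k^{\frac1p-\frac12}+\delta_k^{\beta(k-\sqrt k)-\sqrt k-60}\Big).
$$
If $p<2$ and $\beta>0$, this is at most $\delta_k$ for all $k\geq k(p,\beta)$. Hence $b$ satisfies \eqref{allp}. It is divergence free and smooth outside $\{x_1=0\}$. Also $b^J\to b$ in $\M^1_{1/2}$, and $\|b^J\|_{1,1/2}\leq1$ for all $J$. So all estimates of Section 2 hold uniformly in $J$.

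\subsection*{The effect of one level}
Fix $x_0$ on the line $\{x_1=0\}$. Let $X^J$ be the strong solution from $x_0$ with the smooth drift $b^J$. By \eqref{gauss}, $\P(X^J_s\in E_k)\leq C\theta_k$ for $s\in[\ell_k^2,1]$. Since $\ell_k^2\leq\theta_k$, for all $k,J\geq k_0$ we have
\begin{equation}\label{occ}
\E\int_0^11_{E_k}(X^J_s)\dif s\leq C\theta_k .
\end{equation}

\begin{lemma}\label{Lone}
Let $k_0\leq k\leq J$ and $X=X^J$. Outside an event of probability $C\e^{-2k}$,
\begin{equation}\label{one0}
X_t\notin S_k\quad\text{for all }t\leq t_{k+1},
\end{equation}
and for all $t\leq1$,
\begin{gather}
\Big|\int_0^tb_k(X_s)\dif s-e_{i(k)}\int_0^tH_k(X_s)\cdot\dif W_s\Big|\leq r_k\delta_k^{19},\label{one1}\\
\Big|\int_0^tH_k(X_s)\cdot\dif W_s\Big|\leq r_k\delta_k^{-1},\label{one2}\\
\Big|\int_0^t\big(|H_k|^2-\tfrac12r_k^21_{S_k}\big)(X_s)\dif s\Big|\leq r_k^{5/2}.\label{one3}
\end{gather}
Here $e_1,e_2$ is the standard basis of $\R^2$.
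\end{lemma}

\begin{proof}
Since $t_{k+1}/R_k^2=\e^{-2k}$, \eqref{one0} follows from \eqref{mom}.

On the support of $v_k$ we have $b^J=b_k$. It\^o's formula therefore gives
$$
\int_0^tb_k(X_s)\dif s=\int_0^t\nabla v_k(X_s)\dif W_s+v_k(x_0)-v_k(X_t)+\int_0^t\big((\nabla v_k)b_k\big)(X_s)\dif s .
$$
By \eqref{size} and \eqref{scales}, $|v_k|\leq r_k^{2-o(1)}$. The function $(\nabla v_k)b_k$ is bounded by $Ca_k^2/\rho_k$, and its integral over each cell vanishes because $\operatorname{div}b_k=0$. By Lemma \ref{Lcell}, the supremum of the last term has expectation at most $r_k^{2-o(1)}$.

By \eqref{size} and \eqref{occ}, the $i(k)$-th component of the stochastic integral has expected quadratic variation at most $Ca_k^2\theta_k=Cr_k^2$. For the other component the bound is $Cr_k^2\delta_k^{40}$. The Markov and Doob inequalities now give \eqref{one1} and \eqref{one2} outside an event of probability $C\delta_k$.

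Finally, by \eqref{norm}, the function $|H_k|^2-\frac12r_k^21_{S_k}$ has zero integral on each cell, and it is bounded by $Ca_k^2$. By Lemma \ref{Lcell}, the supremum of the left side of \eqref{one3} has expectation at most $r_k^{3-o(1)}$. This proves \eqref{one3}.
\end{proof}

\subsection*{Separation of two solutions}
The following proposition is the heart of the proof. It says that adding two arbitrarily fine levels moves the solution by a fixed amount.

\begin{proposition}\label{Psep}
For every $J\geq k_0$ and every $x_0$ on the line $\{x_1=0\}$,
$$
\P\big(|X^{J+2}_{t_{k_0}}-X^J_{t_{k_0}}|>w_{k_0}\big)\geq\tfrac12 .
$$
\end{proposition}

\begin{proof}
Write $X:=X^J$, $Y:=X^{J+2}$ and $Z:=Y-X$. For $k_0\leq k\leq J+2$ set
$$
H^X_k(t):=1_{\{k\leq J\}}H_k(X_t),\qquad H^Y_k(t):=H_k(Y_t),\qquad N^k_t:=\int_0^t(H^Y_k-H^X_k)(s)\cdot\dif W_s .
$$
Let $G$ be the event that \eqref{one0}--\eqref{one3} hold for $X$ and all $k_0\leq k\leq J$, and for $Y$ and all $k_0\leq k\leq J+2$. Then $\P(G^c)\leq C\e^{-2k_0}$.

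For $k_0\leq j\leq J$, we say that \emph{stage $j$ succeeds} if $|Z_t|>w_j$ for all $t\in[t_{j+1},t_j]$. Let $\Omega_j$ be the event that $G$ occurs, stage $j$ fails, and the stages $j+1,\dots,J$ succeed. We claim that
\begin{equation}\label{claim}
\P(\Omega_j)\leq Cj^{-3/2}.
\end{equation}
Summing \eqref{claim} over $j\geq k_0$ shows that all stages succeed with probability at least $1/2$, which proves the proposition.

Fix $j$ and put $\Lambda:=\{j,j+1,j+2\}$. On $\Omega_j$, let $\tau$ be the first $t\in[t_{j+1},t_j]$ with $|Z_t|\leq w_j$.

\medskip\noindent
\emph{Step 1. Reduction to three levels.}
On $G$, by \eqref{one0}, no level $k<j$ acts on $X$ or $Y$ before time $t_j$. By \eqref{one1} and \eqref{one2}, for $t\leq t_j$,
\begin{equation}\label{close}
|X_t-x_0-W_t|,\ |Y_t-x_0-W_t|\leq3r_j\delta_j^{-1},\qquad|Z_t|\leq6r_j\delta_j^{-1}.
\end{equation}
By \eqref{scales}, the levels $k\geq j+3$ contribute at most $Cr_{j+3}\delta_{j+3}^{-1}=r_j\delta_j^{17+o(1)}$ to $Z$. Hence on $G$,
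\begin{equation}\label{three}
\big|Z_t-(N^j_t+N^{j+2}_t)e_{i(j)}-N^{j+1}_te_{i(j+1)}\big|\leq w_j,\qquad t\leq t_j .
\end{equation}

\medskip\noindent
\emph{Step 2. Orthogonality.}
Let $O_t$ be the event that at most one of the six vectors $H^X_k(t),H^Y_k(t)$, $k\in\Lambda$, is nonzero. We show that on $\Omega_j$ the event $O_t$ occurs for all $t<\tau$.

The strips $S_k$, $k\in\Lambda$, are at distance at least $R_{j+2}$ from each other, and this exceeds $|Z_t|$ by \eqref{close}. So two vectors with different indices $k$ cannot both be nonzero. Now fix $k\in\Lambda$. If $k>J$ or $t\leq t_{k+1}$, then $H^X_k(t)=0$. Otherwise $t\in[t_{n+1},t_n]$ for some $n$ with $j\leq n\leq k\leq J$. By the definitions of $\Omega_j$ and $\tau$, we then have $|Z_t|>w_n\geq w_k$. Also $|Z_t|\leq6r_j\delta_j^{-1}\leq\ell_k/2$ by \eqref{scales}. So \eqref{miss} shows that $H^X_k(t)$ and $H^Y_k(t)$ are not both nonzero.

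Define, on the whole probability space,
$$
M^1_t:=\int_0^t1_{O_s}\,\dif(N^j_s+N^{j+2}_s),\qquad M^2_t:=\int_0^t1_{O_s}\,\dif N^{j+1}_s .
$$
Then $\langle M^1,M^2\rangle=0$. By the local property of stochastic integrals, almost surely on $\Omega_j$ these martingales coincide up to time $\tau$ with $N^j+N^{j+2}$ and $N^{j+1}$. Since $i(j)\neq i(j+1)$, \eqref{three} gives
\begin{equation}\label{small}
|M^1_\tau|,\ |M^2_\tau|\leq2w_j\quad\text{on }\Omega_j .
\end{equation}

Let $\Theta_s$ be the indicator of the event that $X_s$ or $Y_s$ lies in $\bigcup_{k\in\Lambda}E_k$. Take a linear Brownian motion $\widetilde W$ independent of $W$, and put
$$
\widehat W_t:=\int_0^t(1-\Theta_s)\dif W^1_s+\int_0^t\Theta_s\dif\widetilde W_s .
$$
This is a Brownian motion. It is orthogonal to $M^1$ and $M^2$, whose integrands vanish when $\Theta_s=0$. Knight's theorem \cite[Chapter V, Section 1]{RY} states that pairwise orthogonal continuous local martingales are time changes, by their own brackets, of independent Brownian motions on an extension of the probability space. Thus
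\begin{equation}\label{knight}
M^m_t=B^m(\langle M^m\rangle_t),\quad m=1,2,\qquad\text{with }B^1,B^2,\widehat W\text{ independent}.
\end{equation}

\medskip\noindent
\emph{Step 3. The clocks are almost functions of $\widehat W$.}
Let $\kappa_k:=1$ for $k\leq J$ and $\kappa_k:=\frac12$ for $k>J$. Put
$$
T_k(t):=\int_0^t1_{I_k}(\widehat W_s)\dif s,\qquad\Sigma_1:=\sum_{k\in\{j,j+2\}}\kappa_kr_k^2T_k,\qquad\Sigma_2:=\kappa_{j+1}r_{j+1}^2T_{j+1}.
$$
By \eqref{occ} and Doob's inequality, $\E\sup_{t\leq1}|W^1_t-\widehat W_t|^2\leq C\theta_j$. So outside an event of probability $C\theta_j^{1/3}$ this supremum is at most $\theta_j^{1/3}$. In that case, on $G$, \eqref{close} shows that the first coordinates of $X$ and $Y$ stay within $2\theta_j^{1/3}$ of $\widehat W$ up to time $t_j$.

The time that $\widehat W$ spends before time $1$ within $2\theta_j^{1/3}$ of the endpoints of the intervals $I_k$, $k\in\Lambda$, has expectation at most $C\theta_j^{1/3}$. Outside an event of probability $C\theta_j^{1/12}$ it is at most $\theta_j^{1/4}$. Then the occupation times of $S_k$ by $X$ and by $Y$ differ from $T_k$ by at most $\theta_j^{1/4}$ on $[0,t_j]$.

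By Step 2, on $\Omega_j$ the bracket $\langle M^m\rangle_\tau$ is the sum of the integrals $\int_0^\tau(|H^X_k|^2+|H^Y_k|^2)\dif s$ over the levels $k$ entering $\Sigma_m$. Using \eqref{one3} and $r_j^{1/2}\leq\theta_j^{1/4}$, we conclude that on $\Omega_j$, outside the exceptional events,
$$
|\langle M^m\rangle_\tau-\Sigma_m(\tau)|\leq Cr_j^2\theta_j^{1/4},\qquad\Sigma_m(\tau)\leq2r_j^2,\qquad m=1,2 .
$$
By scaling and a fourth moment bound, the probability that $B^m$ oscillates by more than $w_j$ on some subinterval of $[0,3r_j^2]$ of length $Cr_j^2\theta_j^{1/4}$ is at most $C\theta_j^{1/4}\delta_j^{-60}\leq\delta_j$. Together with \eqref{small} and \eqref{knight}, this gives
\begin{equation}\label{hit}
\P(\Omega_j)\leq C\delta_j+\P\Big(\exists t\in[t_{j+1},t_j]:\ |B^m(\Sigma_m(t))|\leq3w_j\ \text{ for }m=1,2\Big).
\end{equation}

\medskip\noindent
\emph{Step 4. The hitting estimate.}
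Recall that $\sqrt{t_k}=\e^kR_k$ and $I_k\supset[\frac54R_k,\frac74R_k]$. With probability at least $1-C\e^{-k}$, the Brownian motion $\widehat W$ reaches $\frac32R_k$ before time $t_k/2$ and then stays in $I_k$ for a time $\e^{-k}R_k^2$. Hence, outside an event of probability $C\e^{-j}$ which depends only on $\widehat W$,
$$
T_k(t_{j+1})\geq T_k(t_k)\geq\e^{-3k^2},\qquad k=j+1,\ j+2 .
$$
In this case, for all $t\in[t_{j+1},t_j]$,
$$
\tfrac12r_{j+2}^2\e^{-3(j+2)^2}\leq\Sigma_1(t)\leq2r_j^2,\qquad\tfrac12r_{j+1}^2\e^{-3(j+1)^2}\leq\Sigma_2(t)\leq r_{j+1}^2 .
$$
By \eqref{scales}, $\sqrt{\Sigma_m(t)}\geq r_j\delta_j^{12+o(1)}$, and therefore $3w_j\leq\delta_j\sqrt{\Sigma_m(t)}$. We condition on $\widehat W$ and apply Lemma \ref{Lhit} with
$$
\eta=\delta_j,\qquad L_1=Cj^5,\qquad L_2=Cj^2 .
$$
The last probability in \eqref{hit} is then at most $C\e^{-j}+Cj^{7/2}/j^5$. This proves \eqref{claim}.
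\end{proof}

We can now complete the argument.

\begin{proof}[Proof of Theorem \ref{main2}]
For $d\geq3$, replace $b$ by $(b(x_1,x_2),0,\dots,0)$, and likewise $b^J$. The Morrey bounds, the vanishing divergence and the smoothness outside $\{x_1=0\}$ are preserved. So is Proposition \ref{Psep}, because the first two coordinates solve the planar equation. Statement {\bf(A)} follows from Lemmas \ref{Lzv} and \ref{Lapp}.

To prove {\bf(B)}, first let $x_0$ lie on the hyperplane $\{x_1=0\}$, and suppose that there is a strong solution $F(W)$ starting from $x_0$. By uniqueness of the joint law, every solution $(X,W)$ starting from $x_0$ satisfies $X=F(W)$. The triples $(X^J,X^{J+2},W)$ are tight. By Lemma \ref{Lapp}, for any limit point $(X,Y,W)$ both $(X,W)$ and $(Y,W)$ are solutions, so that $X=F(W)=Y$. On the other hand, Proposition \ref{Psep} and the portmanteau theorem give
$$
\P\big(|X_{t_{k_0}}-Y_{t_{k_0}}|\geq w_{k_0}\big)\geq\tfrac12 .
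$$
This is a contradiction.

Now suppose that there is a strong solution $X$ starting from an arbitrary point $x$. Let $\tau$ be its hitting time of $\{x_1=0\}$. The lower bound in \eqref{gauss} and the continuity of paths give $\P(\tau<\infty)>0$. On this event, $W':=W_{\tau+\cdot}-W_\tau$ is a Brownian motion independent of the past up to $\tau$. The process $X_{\tau+\cdot}$ is adapted to the filtration generated by this past and $W'$. For almost every fixed past we therefore obtain a strong solution driven by $W'$ and starting from a point of the hyperplane, which we have just excluded.

So no starting point admits a strong solution. Since weak solutions exist, the Yamada--Watanabe theorem shows that pathwise uniqueness fails from every starting point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor2}]
Take $b$ from Theorem \ref{main2}, let $u$ and $f$ be as in \eqref{u}, and put
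$$
\sigma:=\nabla\Phi\circ\Phi^{-1},\qquad\tilde b:=\lambda u\circ\Phi^{-1}.
$$
Since $|f|\leq2|b|$, the function $f$ also satisfies \eqref{allp}. Hence $\nabla u\in C^\alpha$ for all $\alpha<1$ by \eqref{res}, and $\nabla^2u\in L^p_{loc}$ for all $p<2$ by the Calder\'on--Zygmund inequality. As $\Phi$ is bi-Lipschitz, $\sigma$ and $\tilde b$ have the stated regularity. By \eqref{zv}, $\Phi$ maps two distinct solutions of \eqref{sde} to two distinct solutions of the equation with coefficients $\tilde b$ and $\sigma$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BB} R.~F. Bass and K. Burdzy, On pathwise uniqueness for reflecting Brownian motion in $C^{1+\gamma}$ domains. \emph{Ann. Probab.} 36 (2008), 2311--2331.

\bibitem{BC} R.~F. Bass and Z.-Q. Chen, Brownian motion with singular drift. \emph{Ann. Probab.} 31 (2003), 791--817.

\bibitem{CJ} N. Champagnat and P.-E. Jabin, Strong solutions to stochastic differential equations with rough coefficients. \emph{Ann. Probab.} 46 (2018), 1498--1541.

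\bibitem{CF} F. Chiarenza and M. Frasca, Morrey spaces and Hardy--Littlewood maximal function. \emph{Rend. Mat. Appl.} 7 (1987), 273--279.

\bibitem{CD} G. Crippa and C. De Lellis, Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008), 15--46.

\bibitem{FF} E. Fedrizzi and F. Flandoli, Noise prevents singularities in linear transport equations. \emph{J. Funct. Anal.} 264 (2013), 1329--1354.

\bibitem{Ha} P. Haj\l asz, Sobolev spaces on an arbitrary metric space. \emph{Potential Anal.} 5 (1996), 403--415.

\bibitem{HR} E. Hess-Childs and K. Rowan, Sharp pathwise nonuniqueness for additive SDEs. arXiv:2604.23883.

\bibitem{KS} P. Kim and R. Song, Two-sided estimates on the density of Brownian motion with singular drift. \emph{Illinois J. Math.} 50 (2006), 635--688.

\bibitem{Ki} D. Kinzebulatov, Parabolic equations and SDEs with time-inhomogeneous Morrey drift. arXiv preprint (2023).

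\bibitem{KM} D. Kinzebulatov and K.~R. Madou, Strong solutions of SDEs with singular (form-bounded) drift via R\"ockner--Zhao approach. arXiv preprint (2023).

\bibitem{Kr1} N.~V. Krylov, On strong solutions of It\^o's equations with $\sigma\in W^1_d$ and $b\in L_d$. \emph{Ann. Probab.} 49 (2021), 3142--3167.

\bibitem{Kr2} N.~V. Krylov, On strong solutions of It\^o's equations with $D\sigma$ and $b$ in Morrey classes containing $L_d$. \emph{Ann. Probab.} 51 (2023), 1729--1751.

\bibitem{KR} N.~V. Krylov and M. R\"ockner, Strong solutions of stochastic equations with singular time dependent drift. \emph{Probab. Theory Related Fields} 131 (2005), 154--196.

\bibitem{LG} J.-F. Le Gall, One-dimensional stochastic differential equations involving the local times of the unknown process. In \emph{Stochastic Analysis and Applications}, Lecture Notes in Math. 1095, Springer, 1984, 51--82.

\bibitem{MPZ} S. Menozzi, A. Pesce and X. Zhang, Density and gradient estimates for non degenerate Brownian SDEs with unbounded measurable drift. \emph{J. Differential Equations} 272 (2021), 330--369.

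\bibitem{MNP} S.-E.~A. Mohammed, T.~K. Nilssen and F.~N. Proske, Sobolev differentiable stochastic flows for SDEs with singular coefficients: applications to the transport equation. \emph{Ann. Probab.} 43 (2015), 1535--1576.

\bibitem{RY} D. Revuz and M. Yor, \emph{Continuous Martingales and Brownian Motion}, 3rd ed. Springer, 1999.

\bibitem{RZ} M. R\"ockner and G. Zhao, SDEs with critical time dependent drifts: strong solutions. \emph{Probab. Theory Related Fields} (2025).

\bibitem{SV} D.~W. Stroock and S.~R.~S. Varadhan, \emph{Multidimensional Diffusion Processes}. Springer, 1979.

\bibitem{Ve} A.~Yu. Veretennikov, On strong solutions and explicit formulas for solutions of stochastic integral equations. \emph{Math. USSR Sb.} 39 (1981), 387--403.

\bibitem{XZ} L. Xie and X. Zhang, Sobolev differentiable flows of SDEs with local Sobolev and super-linear growth coefficients. \emph{Ann. Probab.} 44 (2016), 3661--3687. arXiv:1407.5834.

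\bibitem{Zv} A.~K. Zvonkin, A transformation of the phase space of a diffusion process that removes the drift. \emph{Math. USSR Sb.} 22 (1974), 129--149.

\end{thebibliography}

\end{document}
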